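\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
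\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dv}{\operatorname{div}_\mu}
\newcommand{\pt}{\partial}
\newcommand{\om}{\omega}
\newcommand{\g}{\gamma}
\newcommand{\hV}{\widehat V}
\newcommand{\inn}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Lenard--Balescu equations with Coulomb interaction\\ in a Periodic Box}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For Coulomb interactions, the dielectric function in the Lenard--Balescu operator is not bounded away from zero, and the collision kernel grows like a Gaussian in velocity. The nonlinear theory has therefore been confined to regular potentials. We remove this restriction in three dimensions. We construct global solutions near a Maxwellian in a periodic box, for potentials ranging from the regular ones to the unscreened Coulomb potential, and we find the optimal rate of relaxation, which is $\exp(-c(t\log t)^{2/3})$ in the Coulomb case. The perturbation is assumed small relative to the Maxwellian. We show that for long-range potentials the collision operator can be undefined if this assumption is weakened by any power of the velocity.
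\end{abstract}

\tableofcontents

\section{Introduction}

The Lenard--Balescu equation \cite{Balescu,Lenard} describes collisions in a plasma in which each encounter is screened by all the other particles. For a density $F(t,x,v)$ on $\R_+\times\T^3\times\R^3$, it reads
\begin{equation}\label{LB}
\pt_tF+v\cdot\nabla_xF=\nabla_v\cdot\int_{\R^3}B(v,v-v_*;\nabla_vF)\,(F_*\nabla_vF-F\nabla_{v_*}F_*)\dd v_*,\qquad F|_{t=0}=F_0 .
\end{equation}
Here $F_*=F(t,x,v_*)$. The kernel depends on the interaction potential $V$, and on $F$ through the dielectric function $\varepsilon$:
\begin{align}
B(v,w;\nabla_vF)&=\int_{\R^3}(k\otimes k)\,\hV(k)^2\frac{\delta(k\cdot w)}{|\varepsilon(k,k\cdot v;\nabla_vF)|^2}\dd k,\label{kernel}\\
\varepsilon(k,k\cdot v;\nabla_vF)&=1+\hV(k)\int_{\R^3}\frac{k\cdot\nabla_vF(v_*)}{k\cdot(v-v_*)-i0}\dd v_* .\notag
\end{align}
The Maxwellian $\mu=\pi^{-3/2}e^{-|v|^2}$ is a steady state.

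If $\hV\ge0$ is bounded, then $|\varepsilon|\approx1$ near $\mu$ and $B$ is comparable to the Landau kernel. This is the \emph{regular} case. Building on Guo's theory of the Landau equation \cite{Guo02}, Duerinckx and Winter \cite{DW} proved global well-posedness near $\mu$ for spatially homogeneous data. Jung and Nguyen \cite{JN} then treated the periodic box. Both works assume $V\in L^1\cap\dot H^2$ and $xV\in L^2$.

The equation was derived, however, for the Coulomb interaction $\hV=|k|^{-2}\mathbf 1_{|k|\le k_0}$. The cutoff at large $k$ is part of the model, since \eqref{kernel} diverges without it. The point of the model is that it needs no cutoff at small $k$. In this case $\varepsilon$ almost vanishes along the plasma waves. Strain \cite{Strain} showed that $B(v,v-v_*;\nabla\mu)$ then grows like a Gaussian in certain directions, and he proved decay for the linearized homogeneous equation. For the nonlinear equation, even local well-posedness near $\mu$ with homogeneous data is stated as an open question in \cite{DW}. In this paper we solve the inhomogeneous problem globally in time.

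\subsection{Main Results}

We consider the following potentials.
\begin{itemize}
\item[(V)] $\hV\ge0$ is radial, not a.e.\ zero, and bounded outside each neighborhood of $0$, with $\int_{|k|>1}|k|\hV^2\dd k<\infty$. Near $k=0$, either $\hV$ is bounded, in which case we set $s=0$, or $\hV=|k|^{-s}\chi(|k|)$ with $0<s\le2$, $\chi$ real analytic near $0$, and $\chi(0)>0$.
\end{itemize}
The Coulomb interaction, with a sharp or a smooth cutoff, has $s=2$. The isotropic potentials of \cite{DW,JN} have $s=0$. We fix $\ell\in(\frac12,1)$, write $F=\mu(1+h)$, and set
\[
[h_0]:=\|h_0\|_{W^{4,\infty}(\T^3\times\R^3)}+\|\inn v^{-\ell}h_0\|_{H^7(\T^3\times\R^3)} .
\]

\begin{theorem}[Global well-posedness]\label{thm1}
Assume {\rm(V)}. There are $\epsilon_0,\epsilon_1,C>0$ such that the following holds. If $F_0=\mu(1+h_0)$ satisfies
\begin{equation}\label{data}
[h_0]\le\epsilon_0,\qquad\iint_{\T^3\times\R^3}(1,v,|v|^2)\,\mu h_0\dd x\dd v=0,
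\end{equation}
then \eqref{LB} has a global strong solution $F=\mu(1+h)\ge\mu/2$ with
\[
\tn h_{[0,\infty)}\le C[h_0].
\]
It is the only solution with $\tn h_{[0,\infty)}\le\epsilon_1$. The norm $\tn\cdot$ is defined in \eqref{norm}. In particular, $|h|+|\nabla_xh|+\inn v^{-1}|\nabla_vh|\le C[h_0]$ for all $(t,x,v)$.
\end{theorem}

\begin{theorem}[Optimal rate of relaxation]\label{thm2}
Let $\Gamma(t)=(t\log(2+t))^{2/3}$ if $s=2$, and $\Gamma(t)=t^{2/3}$ if $s<2$. There are $c,C>0$ such that the solutions of Theorem \ref{thm1} satisfy
\[
\|\mu^{-1/2}(F(t)-\mu)\|_{L^2_{x,v}}\le Ce^{-c\Gamma(t)}[h_0].
\]
Conversely, for each $t\ge1$ there is $h_0\ne0$ satisfying \eqref{data} for which the left-hand side is at least $e^{-C\Gamma(t)}[h_0]$.
\end{theorem}

The best rate obtained in \cite{Strain} for the linearized Coulomb problem is $e^{-ct^{2/3}}$. Theorem \ref{thm2} shows that the Coulomb plasma relaxes strictly faster than this, whereas a regular one does not.

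In \cite{DW,JN} the small quantity is $\sqrt\mu\,h_0$ rather than $h_0$. For long-range potentials, no theorem can hold under such an assumption.

\begin{proposition}[The weight on the data is sharp]\label{prop3}
Assume {\rm(V)} with $s>0$. There is a sequence $h_i\in C_c^\infty(\R^3_v)$, with $F_i=\mu(1+h_i)>0$ and $\int(1,v,|v|^2)\mu h_i\dd v=0$, such that $\|\inn v^{-\sigma}h_i\|_{H^N}\to0$ for all $\sigma>0$ and all $N$, while none of the diffusion matrices $\int B(v,v-v_*;\nabla F_i)F_i(v_*)\dd v_*$ is locally integrable.
\end{proposition}

The results have three limitations. We work only in dimension three. For regular potentials, \cite{JN} allows more slowly decaying data than we do. Finally, the $H^7$ part of $[h_0]$ requires some decay of $h_0$. Any power beyond $|v|^{-1/2}$ is enough, for $\ell$ close to $1$, and we do not know whether this decay can be dispensed with. We now describe the proof.

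\subsubsection*{Cancellation at the Plasma Resonance}

Let $M(\om,u)$ be the integral of $F$ over the plane $\om\cdot v=u$. At large $u$, the radial integral in \eqref{kernel} is concentrated on the plasma wave of phase velocity $u$, and it has size $1/(u^2|\pt_uM|)$. This was computed at $F=\mu$ in \cite{Strain}. In the equation this factor always multiplies $M$ or $\pt_uM$. The tail of $F$ thus enters the coefficients only through $\pt_u\log M$, and the Gaussian growth cancels at the nonlinear level (Lemma \ref{lem:a}). To use this, we must propagate the bounds $|h|\ll1$ and $|\nabla_vh|\ll\inn v$ for all times, with no Gaussian weight to spare.

\subsubsection*{Transport and Time-Dependent Weights}

Free transport makes $\nabla_vh$ grow like $t$. Radial diffusion, of strength about $\inn v^{-3}$, stops this growth at $t\approx\inn v$, which is just in time. We capture this with a quadratic form in $(\nabla_xh,\nabla_vh)$ that depends on $t$ and $v$ (Lemma \ref{lem:point}). Such twisted forms are due to H\'erau \cite{Herau} and Villani \cite{Villani}. For their pointwise use in Fokker--Planck equations, see \cite{GW,PR}. We also use the vector field $\nabla_v+t\nabla_x$, as is done for the Landau equation in \cite{CLN}.

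\subsubsection*{Coupling of $L^2$ and $L^\infty$ Bounds}

The nonlocal term produces tails of size $|v|^{-1}$ in $h$, which is why we need $\ell>\frac12$. With such a weight, Sobolev embedding does not bound $h$. We show instead that, for $\ell<1$, the $L^2$ dissipation controls the nonlocal term in $L^1_tL^\infty_{x,v}$, and we then apply the maximum principle. This is in the spirit of Guo's $L^2$--$L^\infty$ method \cite{Guo10}. The gain comes from weighted estimates for the Radon transform, a tool already applied to this equation in \cite{DW}.

\subsection{Notations}

We take $\T=\R/2\pi\mathbb Z$ and write $\cT=\pt_t+v\cdot\nabla_x$ and $\dv=(\nabla_v-2v)\cdot{}$. The norms of $L^2(\mu\dd v)$ and $L^2(\mu\dd x\dd v)$ are $|\cdot|_\mu$ and $\|\cdot\|_\mu$. The orthogonal projection of $L^2(\mu\dd v)$ onto $\operatorname{span}\{1,v,|v|^2\}$ is $\bP$. For a matrix $A$ we put $|y|_A^2=y\cdot Ay$. Constants may depend on $V$ and $\ell$, but not on time unless indicated.

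We work both on $\R^3_v$ and on the cylinder $\cY=\Sp_\om\times\R_u$, where a prime denotes $\pt_u$. \emph{The letter $r$ stands for $\inn v$ in a function on $\R^3$, and for $\inn u$ in a function on $\cY$.} The same convention applies to all weights that depend on $r$. We set
\[
\fl=1+\log r,\qquad
\alpha=\begin{cases}r^{-3}\fl,&s=2,\\ r^{-3},&s<2,\end{cases}\qquad
\beta=\begin{cases}8/s-1,&s>0,\\4,&s=0.\end{cases}
\]
Then $\beta\ge3$, $r^{-\beta}\fl\lesssim\alpha$, and $r^2\alpha$ is nonincreasing in $r\ge1$.

\subsection{Organization of the Paper}

Section \ref{sec:pre} rewrites the equation and collects the tools. Section \ref{sec:non} bounds the nonlinear coefficients, and Section \ref{sec:en} contains the linear estimates. The three main results are proved in Sections \ref{sec:1}--\ref{sec:3}.

\section{Preliminaries}\label{sec:pre}

\subsection{Perturbations}

The Radon transform and its adjoint are
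\[
\cR f(\om,u)=\int_{\om^\perp}f(u\om+\eta)\dd\eta,\qquad\cR^*\phi(v)=\int_{\Sp}\phi(\om,\om\cdot v)\dd\om .
\]
The Fourier transform of $\cR f(\om,\cdot)$ is the restriction of $\widehat f$ to $\R\om$. Hence, by Plancherel's theorem,
\begin{equation}\label{planch}
\|\pt_u\cR f\|_{L^2(\cY)}=C\|f\|_{L^2(\R^3)}.
\end{equation}
Let $M_0=\cR\mu=\pi^{-1/2}e^{-u^2}$ and $\Pi h=\cR(\mu h)/M_0=\pi^{-1}\int_{\om^\perp}h(u\om+\eta)e^{-|\eta|^2}\dd\eta$. Then
\begin{equation}\label{Picomm}
\pt_u\Pi h=\Pi(\om\cdot\nabla_vh),\qquad(\om\wedge\nabla_\om)\Pi h=\Pi(v\wedge\nabla_vh),
\end{equation}
where the second identity holds because $\Pi$ commutes with rotations. For $F=\mu(1+h)$, put
\[
m=\Pi h,\qquad n=\log(1+m),\qquad M=\cR F=M_0(1+m).
\]
Let $\mathsf Hf(u)=\mathrm{p.v.}\int f(y)(u-y)^{-1}\dd y$. For $k=\rho\om$, Plemelj's formula gives $\varepsilon=1+\hV(\rho)\Psi(\om,\om\cdot v)$, with
\[
\Psi=-p+iq,\qquad p=-\mathsf HM',\qquad q=\pi M'=\pi M(n'-2u).
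\]
In polar coordinates, the right-hand side of \eqref{LB} equals $\nabla_v\cdot\int_{\Sp}\om J(\Psi)(M\om\cdot\nabla_vF-M'F)\dd\om$, where
\[
J(\Psi)=\int_0^\infty\frac{\rho^3\hV(\rho)^2}{|1+\hV(\rho)\Psi|^2}\dd\rho .
\]
Define
\[
a=MJ(\Psi),\qquad A=\cR^*(a\,\om\otimes\om),\qquad b=\cR^*(an'\om),\qquad\fc=\dv b=\cR^*\big((\pt_u-2u)(an')\big).
\]
Thus $A=\int BF_*\dd v_*$, and \eqref{LB} becomes
\begin{equation}\label{eqh}
\cT h=\dv\big(A\nabla_vh-(1+h)b\big).
\end{equation}
Mass, momentum and energy are conserved. Indeed, $\Pi(a\,\om\cdot\nabla_vh-(1+h)an')=0$, while $\om\cdot\nabla_v\psi$ depends only on $(\om,\om\cdot v)$ for $\psi=1,v,|v|^2$.

Let $p_0,a_0,A_0$ be the values at $h=0$, and put $\tilde a=a-a_0$ and $\tilde A=A-A_0$. We use two forms of \eqref{eqh}. The first is
\begin{equation}\label{form1}
\cT h=\cL_0h+\nabla_v\cdot(\tilde A\nabla_vh)-\tilde U\cdot\nabla_vh+S,
\end{equation}
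where $\cL_0=\dv A_0\nabla_v=:A_0:\nabla_v^2+U_0\cdot\nabla_v$ and
\[
\tilde U=2\tilde Av+b=\cR^*\big((2u\tilde a+an')\om\big),\qquad S=-\fc\,(1+h).
\]
The second isolates the linearized operator $Lh=\dv(A_0\nabla_vh-\cR^*(a_0m'\om))$:
\begin{equation}\label{form2}
\cT h=Lh+\dv\bG,\qquad\bG=\int_{\Sp}\om\,\big(\tilde a\,\om\cdot\nabla_vh-\tilde an'-an'h+a_0mn'\big)\Big|_{u=\om\cdot v}\dd\om .
\end{equation}

\subsection{The Dielectric Function}

We measure the perturbation by
\[
Y=(m,\ \inn u^{-1}n',\ \zeta),\qquad\zeta=\inn u^2(p-p_0)=-\inn u^2\,\mathsf H\pt_u\cR(\mu h).
\]

\begin{lemma}\label{lem:a}
There are $\epsilon_*>0$ and a smooth function $\fa(u,y)$ on $\R\times\{y\in\R^3:|y|\le\epsilon_*\}$ such that $a=\fa(u,Y)$ whenever $|Y|\le\epsilon_*$. For all $i,j\ge0$,
\begin{equation}\label{symbol}
|\pt_u^i\nabla_y^j\fa|\lesssim r^{-\beta-i},\qquad|\pt_u^i\nabla_y^j\pt_{y_1}\fa|\lesssim e^{-u^2/2},\qquad|\nabla_y\fa|\lesssim a_0 .
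\end{equation}
The function $a_0=\fa(\cdot,0)$ is even and satisfies $a_0\gtrsim M_0$. If $s>0$, then $a_0\approx r^{-\beta}$.
\end{lemma}

\begin{proof}
Set $\fa=M_0(1+y_1)J(-p+iq)$, with $p=p_0+r^{-2}y_3$ and $q=\pi M_0(1+y_1)(ry_2-2u)$. The function $\mathsf HM_0=2e^{-u^2}\int_0^ue^{y^2}\dd y$ is twice Dawson's integral. Hence $p_0$ is even, $p_0(0)=-2$, $u^2p_0\to1$ at infinity, and $|\pt_u^ip_0|\lesssim r^{-2-i}$.

For $\Psi$ in a compact subset of $\mathbb C\setminus(-\infty,0]$ we have $|1+\hV\Psi|\gtrsim1+\hV$, so $J$ is smooth and positive there. When $y=0$, we have $\Psi=2$ at $u=0$ and $q\neq0$ for $u\ne0$. This proves the lemma for $u$ in any bounded set.

For large $|u|$ we have $p\approx u^{-2}$ and $0<|q|\le p/10$. If $s=0$, then $J$ is also smooth and positive near $\Psi=0$, and the lemma follows.

Let $s>0$ and fix a small $\rho_0>0$. The part of $J$ with $\rho>\rho_0$ is smooth near $\Psi=0$. For $\rho<\rho_0$, substitute $\xi=1/\hV(\rho)$. Since $\xi^{1/s}=\rho\chi(\rho)^{-1/s}$ has an analytic inverse, we obtain $\rho^3\dd\rho=\varrho(\xi)\dd\xi$, where $\varrho(\xi)=\xi^{4/s-1}\tilde\chi(\xi^{1/s})$ with $\tilde\chi$ analytic and $\tilde\chi(0)>0$. This part of $J$ is
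\[
\int_0^{\xi_0}\frac{\varrho(\xi)\dd\xi}{(\xi-p)^2+q^2}=\frac{\operatorname{Im}\Phi(p+i|q|)}{|q|},\qquad\Phi(z)=\int_0^{\xi_0}\frac{\varrho(\xi)}{\xi-z}\dd\xi .
\]
Deform the path into the segment from $0$ to $\xi_0e^{-i\pi/4}$, followed by the arc to $\xi_0$. Since $|\varrho(\xi)|\lesssim|\xi|$, this continues $\Phi$ from the upper half-plane to a bounded holomorphic function on $\{|\arg z|<\pi/8,\ |z|<\xi_0/2\}$. On the real axis, $\operatorname{Im}\Phi(p)=\pi\varrho(p)$. Therefore
\[
\operatorname{Im}\Phi(p+i|q|)=\pi\varrho(p)+|q|\int_0^1\operatorname{Re}\Phi'(p+i\vartheta|q|)\dd\vartheta .
\]
By Cauchy's estimates, for small $p>0$ and $|q|\le p/10$,
\begin{equation}\label{Jres}
J=\frac{\pi\varrho(p)}{|q|}+\mathcal E(p,|q|),\qquad|\nabla^j\mathcal E|\lesssim p^{-j-1}.
\end{equation}
For large $|u|$, this gives
\[
\fa=\frac{\varrho(p_0+r^{-2}y_3)}{|2u-ry_2|}+M_0(1+y_1)\,\mathcal E(p,|q|).
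\]
The first term does not depend on $y_1$, is comparable to $r^{-2(4/s-1)-1}=r^{-\beta}$, and obeys the first bound in \eqref{symbol}. The second term and all its derivatives are $O(e^{-u^2/2})$.
\end{proof}

The first part of the next lemma is due to Strain \cite{Strain} in the Coulomb case and to Duerinckx and Winter \cite{DW} in the regular case.

\begin{lemma}\label{lem:A}
We have $A_0v=\alpha_1v$, with $\alpha_1\approx\alpha$ and $|\nabla^j\alpha_1|\lesssim\alpha r^{-j}$, and
\begin{equation}\label{A0}
|y|_{A_0}^2\approx\alpha|y|^2+r^{-3}|v\wedge y|^2,\qquad|A_0^{-1/2}\om|\lesssim r^{1/2}\inn{\om\cdot v},\qquad|\nabla_v\cdot(A_0v)|\lesssim\alpha/\fl .
\end{equation}
Moreover $|U_0|\lesssim r\alpha$, and for $\g\ne0$ and every symmetric matrix $H$,
\begin{equation}\label{dA0}
|\pt_v^\g A_0:H|\lesssim\alpha^{1/2}|A_0^{1/2}H|,\qquad|\pt_v^\g U_0|\lesssim\alpha .
\end{equation}
\end{lemma}

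\begin{proof}
Since $A_0$ is smooth and positive definite, we may assume $\rho=|v|\ge1$. The eigenvalues of $A_0$ on $\R v$ and $v^\perp$ are
\[
\alpha_1=\frac{4\pi}{\rho^3}\int_0^\rho u^2a_0\dd u\approx\alpha,\qquad\alpha_2=\frac{2\pi}\rho\int_0^\rho\Big(1-\frac{u^2}{\rho^2}\Big)a_0\dd u\approx r^{-1}.
\]
In particular $\nabla_v\cdot(A_0v)=4\pi a_0(\rho)$, and \eqref{A0} follows. By \eqref{symbol}, $|\nabla^j\alpha_1|\lesssim\alpha r^{-j}$ and $|\nabla^jA_0|\lesssim r^{-1-j}$. This gives the bounds on $U_0=\nabla_v\cdot A_0-2\alpha_1v$, and \eqref{dA0} for $|\g|\ge2$.

For $|\g|=1$, note that $v\cdot(\pt^\g A_0)v=\rho^2\pt^\g\alpha_1$. Let $P^\perp$ be the projection onto $v^\perp$. As $H$ is symmetric, $|\pt^\g A_0:H|\lesssim r^{-2}|P^\perp H|+\alpha|H|\lesssim\alpha^{1/2}|A_0^{1/2}H|$.
\end{proof}

We also record a consequence of the Cauchy--Schwarz inequality. For any function $f(\om)$,
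\begin{equation}\label{CS}
\Big|A_0^{-1/2}\int_{\Sp}\om\,a_0(\om\cdot v)f\dd\om\Big|^2\le\int_{\Sp}a_0(\om\cdot v)f^2\dd\om .
\end{equation}

\subsection{Energy Norms}

We introduce the following functions of $(t,r)$:
\[
\tau=1+t,\qquad\nu=\alpha+\frac1\tau,\qquad\Theta=\tau\nu,\qquad\kappa^2=1+\frac\alpha{\nu^3},\qquad\lambda^2=\frac1{\tau^2}+\frac\alpha\nu .
\]
Each $x$-derivative will carry the weight $\kappa$, and each $v$-derivative the weight $\lambda$. They satisfy
\begin{equation}\label{kl}
\begin{gathered}
1\le\kappa\lesssim\nu^{-1}\le\tau,\qquad\kappa\le\tau\lambda\le\Theta\kappa,\qquad1\lesssim\lambda^{-1}\lesssim\min(r,\nu^{-1}),\\
\lambda^{-1}\le(\nu/\alpha)^{1/2}\le r^{3/2}(\Theta/\tau)^{1/2}.
\end{gathered}
\end{equation}
To see that $\lambda^{-1}\lesssim r$, use $\lambda^{-1}\le\tau$ when $\tau\le r$, and $\lambda^{-2}\le1+r^3/\tau$ when $\tau\ge r$. It follows that $\nu\le r^{-1}+\tau^{-1}\lesssim\lambda$. The other bounds are immediate.

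For $\g=(\g_x,\g_v)\in\mathbb N^3\times\mathbb N^3$, let $\Lambda_\g=\kappa^{|\g_x|}\lambda^{|\g_v|}$. We write $\pt^\g=\pt_x^{\g_x}\pt_v^{\g_v}$ on $\R^3$ and $\pt^\g=\pt_x^{\g_x}\pt_u^{|\g_v|}$ on $\cY$, so that $\pt^\g\cR^*\phi=\cR^*(\om^{\g_v}\pt^\g\phi)$. The functions $\lambda$, $\Theta$ and $\Theta\kappa$ are nonincreasing in $r$, and $\Lambda_\g\le\tau^{|\g_x|}\lambda^{|\g|}\le\Theta^{|\g|}\Lambda_\g$. Hence, for $|u|\le|v|$,
\begin{equation}\label{transfer}
\Lambda_\g(v)\le(\Theta^{|\g|}\Lambda_\g)(u),\qquad(\lambda^{-1}\Lambda_\g)(v)\le(\lambda^{-1}\Theta^{|\g|}\Lambda_\g)(u)\quad\text{if }\g\neq0 .
\end{equation}
On both spaces we use the pointwise quantities $|f|_j^2=\sum_{|\g|\le j}\Lambda_\g^2|\pt^\g f|^2$. By Leibniz's rule,
\begin{equation}\label{prod}
|fg|_j\lesssim|f|_j|g|_3+|f|_3|g|_j\qquad(j\le7).
\end{equation}

Let $\delta=(1-\ell)/7$, fix $c_0>0$ with $20c_0\alpha\le\alpha_1$, and define
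\[
w=\tau^{-\delta}r^{-\ell}(1+c_0\alpha\tau)^{10}\approx\tau^{-\delta}r^{-\ell}\Theta^{10}=\tau^{10-\delta}r^{-\ell}\nu^{10}.
\]
Since $(\tau r^{-3})^{2\delta}\le\Theta$ and $\nu\ge r^{-3}$, we have
\begin{equation}\label{w}
\Theta^8r^{\delta-1}\lesssim\tau^{-\delta}w,\qquad r^{-31}\lesssim\tau^{\delta-10}w .
\end{equation}
The energy $E(t)$ and the dissipation $D(t)$ are given by
\[
g_j^2=\nu|h|_j^2+\sum_{|\g|\le j}\Lambda_\g^2|\nabla_v\pt^\g h|_{A_0}^2,\qquad\fd_j=\|wg_j\|_{L^2_v},\qquad E=\big\|w|h|_7\big\|_{L^2_{x,v}}^2,\qquad D=\|\fd_7\|_{L^2_x}^2 .
\]
Since $\kappa\ge1$, the embedding $H^2_x\subset L^\infty_x$ gives
\begin{equation}\label{sob}
\big\|w|h|_5\big\|_{L^\infty_xL^2_v}\lesssim E^{1/2},\qquad\|\fd_5\|_{L^\infty_x}\lesssim D^{1/2}.
\end{equation}
For a time interval $I$, we set
\begin{equation}\label{norm}
\tn h_I=X_I+Z_I,\qquad X_I^2=\sup_IE+\int_ID\dd t,\qquad Z_I=\sup_I\big\||h|_4\big\|_{L^\infty_{x,v}}.
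\end{equation}
Note that $\tn h_{\{0\}}\approx[h_0]$. A \emph{strong solution} is a function $h$ that is continuous in time with values in $L^2(\mu\dd x\dd v)$, has finite norm, and solves \eqref{eqh} in distributions. For the solutions we construct, the bounds of Section \ref{sec:non} show that every term of \eqref{form1} is a function.

\subsection{Estimates for the Radon Transform}

Call a positive weight $W(t,r)$ \emph{tame} if $|r\pt_rW|\lesssim W$ uniformly in $t$. All products of powers of the weights above are tame. Let $\Pi^+f=\int_{\om^\perp}f(u\om+\eta)e^{-|\eta|^2/2}\dd\eta$.

Since $\inn u\le\inn{u\om+\eta}\le\inn u\inn\eta$, a tame weight can be moved inside $\Pi$ or $\Pi^+$ at the cost of a power of $\inn\eta$. Thus \eqref{Picomm}, \eqref{A0} and \eqref{kl} give
\begin{equation}\label{phi}
|m|_j\lesssim\Pi^+|h|_j,\qquad\phi_j:=|m'|_j+\lambda^{-1}|m|_j\lesssim\Pi^+(\alpha^{-1/2}g_j),\qquad\phi_j+|\nabla_\om m|_j\lesssim\Pi^+(r^{3/2}g_j).
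\end{equation}

\begin{lemma}\label{lem:R}
Let $W$ be tame, let $f\ge0$ be a function on $\R^3$, and let $\psi$ be a function on $\cY$.
\begin{itemize}
\item[(i)] $\|W\Pi^+f\|_{L^\infty}\lesssim\|Wf\|_{L^\infty}$ and $\|W\Pi^+f\|_{L^2(\cY)}\lesssim\|r^{-1}Wf\|_{L^2}$.
\item[(ii)] $\|r^{1/2}\cR^*(W\Pi^+f)\|_{L^\infty}\lesssim\|r^{-1/2}Wf\|_{L^2}$.
\item[(iii)] If $r^{\ell'}W$ is comparable to a nonincreasing function of $r$ for some $\ell'>\frac12$, then
\[
\|W\cR^*\pt_u\psi\|_{L^2}\lesssim\|W\psi\|_{L^2(\cY)},\qquad\|W\cR^*\psi\|_{L^2}\lesssim\|rW\psi\|_{L^2(\cY)}.
\]
\item[(iv)] With the functions on the right evaluated at $(\om,\om\cdot v)$,
\[
|\cR^*\pt_u\psi(v)|\lesssim\inn v^{\delta-1}\big(\|\pt_u\psi\|_{L^2_\om}+\|\nabla_\om\psi\|_{L^2_\om}+\|\psi\|_{L_\om^{2/\delta}}\big).
\]
\item[(v)] $\int_\cY M_0\,(m^2+m'^2+\zeta^2)\lesssim|h|_\mu^2$.
\end{itemize}
\end{lemma}

\begin{proof}
In (i) and (ii) we may take $W=1$, provided we replace the Gaussian by $e^{-|\eta|^2/4}$. Then (i) follows from the Cauchy--Schwarz inequality and $\int_{\Sp}e^{-|\om\wedge v|^2/4}\dd\om\lesssim r^{-2}$.

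(ii) Fix $v$, and write $u=\om\cdot v$, $\varpi=v-u\om$ and $v_*=u\om+\eta$. Then $|v-v_*|=|\varpi-\eta|$, and $\int_{\om^\perp}|\varpi-\eta|^{-1}e^{-|\eta|^2/4}\dd\eta\lesssim\inn\varpi^{-1}$. By the Cauchy--Schwarz inequality in $\eta$,
\[
\int_{\Sp}\inn\varpi\Big(\int_{\om^\perp}fe^{-|\eta|^2/4}\dd\eta\Big)^2\dd\om\lesssim\int_{\R^3}f(v_*)^2\int_{\Sp}|v-v_*|\,\delta(\om\cdot(v-v_*))\,e^{-|\om\wedge v_*|^2/4}\dd\om\dd v_* .
\]
The inner integral on the right is the integral of $e^{-|\om\wedge v_*|^2/4}$ over a great circle, so it is $O(\inn{v_*}^{-1})$. We conclude by the Cauchy--Schwarz inequality in $\om$, since $\int_{\Sp}\inn\varpi^{-1}\dd\om\lesssim\inn v^{-1}$.

(iii) By \eqref{planch} and duality, $\cR^*\pt_u$ maps $L^2(\cY)$ to $L^2(\R^3)$. Its values on $\{r<2^{j+1}\}$ depend only on those of $\psi$ on $\{r<2^{j+1}\}$. Hence
\[
\|W\cR^*\pt_u\psi\|_{L^2}^2\lesssim\sum_{j\ge0}W(2^j)^2\|\mathbf 1_{r<2^{j+1}}\psi\|_{L^2}^2\lesssim\|W\psi\|_{L^2}^2 .
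\]
For the second bound, choose $\sigma\in(0,1)$ with $\sigma+2\ell'>2$. As $\cR^*(r^{-\sigma})\lesssim r^{-\sigma}$, the Cauchy--Schwarz inequality gives $W^2|\cR^*\psi|^2\lesssim r^{-\sigma-2\ell'}\cR^*(r^{\sigma+2\ell'}W^2\psi^2)$. Integrate in $v$ and use $\cR(r^{-\sigma-2\ell'})\lesssim r^{2-\sigma-2\ell'}$.

(iv) On $\Sp$, the gradient of $\om\mapsto\psi(\om,\om\cdot v)$ is $\nabla_\om\psi+\varpi\pt_u\psi$, and the divergence of $\varpi\inn\varpi^{-2}$ is $-2u\inn\varpi^{-4}$. Integration by parts gives
\[
\cR^*\pt_u\psi=\int_{\Sp}\Big(\frac{\pt_u\psi-\varpi\cdot\nabla_\om\psi}{\inn\varpi^2}+\frac{2u\psi}{\inn\varpi^4}\Big)\dd\om .
\]
Both $\|\inn\varpi^{-1}\|_{L^2_\om}$ and $\|u\inn\varpi^{-4}\|_{L_\om^{2/(2-\delta)}}$ are $O(\inn v^{\delta-1})$.

(v) The bound for $\zeta$ follows from \eqref{planch} and the $L^2$ boundedness of $\mathsf H$. Let $H_j$ be the orthonormal Hermite polynomials for $M_0$, so that $H_j'=\sqrt{2j}\,H_{j-1}$. Put $H_j^\om(v)=H_j(\om\cdot v)$, and let $h^{(j)}$ be the component of $h$ of Hermite degree $j$. Then $m=\sum_j\inn{h^{(j)},H_j^\om}_\mu H_j(u)$. By Mehler's formula, $\inn{H_j^\om,H_j^{\om'}}_\mu=(\om\cdot\om')^j$. Since $\int_{\Sp}|\om\cdot\om'|^j\dd\om'=4\pi/(j+1)$, Schur's test gives
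\[
\int_{\Sp}|\inn{h^{(j)},H_j^\om}_\mu|^2\dd\om\le\frac{4\pi}{j+1}|h^{(j)}|_\mu^2 .
\]
Multiply by $1+2j$ and sum over $j$.
\end{proof}

\subsection{Linearized Collision Operator}

The Dirichlet form of $L$ is
\[
\cQ(g)=-\inn{Lg,g}_\mu=\iint\mu\,a_0\,|\om\cdot\nabla_vg-\pt_u\Pi g|^2\dd\om\dd v=\int\mu|\nabla_vg|_{A_0}^2\dd v-\int_\cY M_0a_0|\pt_u\Pi g|^2 .
\]
If $a_0$ is replaced by $M_0$, this becomes a multiple of
\[
\iint\mu\mu_*\,\frac{|(v-v_*)\wedge(\nabla g-(\nabla g)_*)|^2}{|v-v_*|^{3}}\dd v\dd v_*,
\]
the Dirichlet form of the linearized Landau--Coulomb operator. By \cite{DL} and \cite{Guo02}, that form is at least $c|r^{-1/2}(I-\bP)g|_\mu^2$. As $a_0\gtrsim M_0$, we get
\begin{equation}\label{landau}
|r^{-1/2}(I-\bP)g|_\mu^2\lesssim\cQ(g).
\end{equation}

\begin{lemma}\label{lem:coer}
Let $|g|_\cD^2=\int\mu(|\nabla_vg|_{A_0}^2+r^2\alpha|g|^2)\dd v$. Then $|g|_\cD^2\lesssim\cQ(g)+|\bP g|_\mu^2$.
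\end{lemma}

\begin{proof}
Using a smooth cutoff, write $g=g^\flat+g^\sharp$ with supports in $\{r\le2R\}$ and $\{r\ge R\}$. Lemma \ref{lem:R}(v) gives $\int M_0a_0|\pt_u\Pi g^\flat|^2\le C_R|r^{-1/2}g|_\mu^2$. By the Cauchy--Schwarz inequality, $|\pt_u\Pi g^\sharp|^2\lesssim\Pi(e^{-|\om\wedge v|^2/2}|\nabla_vg^\sharp|^2)$. Therefore
\[
\int_\cY M_0a_0|\pt_u\Pi g^\sharp|^2\lesssim\int\mu|\nabla_vg^\sharp|^2\int_{\Sp}\inn{\om\cdot v}^{-3}e^{-|\om\wedge v|^2/2}\dd\om\dd v\lesssim\int\mu r^{-5}|\nabla_vg^\sharp|^2\dd v .
\]
Taking $R$ large, we obtain $\int\mu|\nabla_vg|_{A_0}^2\lesssim\cQ(g)+|r^{-1/2}g|_\mu^2$. The identity $\int\nabla_v\cdot(\mu\alpha|g|^2v)=0$ yields $\int\mu r^2\alpha|g|^2\lesssim\int\mu\alpha(|\nabla_vg|^2+|g|^2)$. We conclude by \eqref{landau}.
\end{proof}

\section{Nonlinear Collision Operator}\label{sec:non}

The coefficients of \eqref{form1} will be measured by
\[
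\fk_j(t,x)=\sup_v\Big(\sum_{1\le|\g|\le j}\lambda^{-1}\Lambda_\g|A_0^{-1/2}\pt^\g\tilde A|+\sum_{|\g|\le j}\Lambda_\g|A_0^{-1/2}\pt^\g\tilde U|\Big),\qquad\fk(t)=\|\fk_7\|_{L^2_x}+\|\fk_5\|_{L^\infty_x}.
\]

\begin{proposition}\label{prop:N}
Suppose that $\tn h_{\{t\}}\le\epsilon$ at some time $t$, with $\epsilon$ small. Then, at that time,
\begin{gather}
|Y|\lesssim\epsilon,\qquad|\tilde a|\lesssim\epsilon a_0,\qquad|y\cdot\tilde Ay|\lesssim\epsilon|y|_{A_0}^2,\label{N1}\\
\fk\lesssim D^{1/2},\label{N2}\\
\big\|w\,\fl\,\nu^{-1/2}|\fc|_7\big\|_{L^2_{x,v}}\lesssim D^{1/2},\label{N3}\\
\big\||\fc|_4\big\|_{L^\infty_{x,v}}\lesssim\tau^{-\frac12-\delta}D^{1/2}.\label{N4}
\end{gather}
Moreover, with $\|g\|_\cD^2=\int|g|_\cD^2\dd x$, the flux in \eqref{form2} satisfies
\begin{equation}\label{N5}
\|A_0^{-1/2}\bG\|_\mu\lesssim\epsilon\|h\|_\cD,\qquad\sum_{|\g|\le7}\|A_0^{-1/2}\pt_x^\g\bG\|_\mu\lesssim\epsilon\tau^{\delta-10}D^{1/2}.
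\end{equation}
\end{proposition}

The weights and $A_0$ are comparable at points within unit distance of each other. By mollification, we may therefore assume in the proof that $h$ is smooth.

\subsection{Bounds on the Cylinder}

Let $z_j(t,x,\om)=\sum_{|\g|\le j}\sup_u|\pt^\g\zeta|$.

\begin{lemma}\label{lem:cyl}
Under the assumption of Proposition \ref{prop:N}, for $j\le7$ we have
\begin{gather}
|\zeta|_j\lesssim\nu^{-7}z_j,\qquad\|z_j\|_{L^2_\om}\lesssim\tau^{\delta-10}\fd_j,\qquad|\zeta|_3\lesssim\epsilon\tau^{-1},\label{zeta}\\
|m|_4+|Y|_3\lesssim\epsilon,\qquad\phi_3\lesssim\epsilon\lambda^{-1},\qquad|n|_j\lesssim|m|_j\lesssim\phi_j,\qquad|n'|_j\lesssim\phi_j,\label{low}\\
|\tilde a|_j\lesssim r^{-\beta}\big(r^{-1}\phi_j+|\zeta|_j\big),\qquad|an'|_j\lesssim r^{-\beta}\big(\phi_j+\lambda^{-1}|\zeta|_j\big),\label{ta}\\
|u\tilde an'|_j\lesssim r^{-\beta}\big((\nu/\alpha)^{1/2}\phi_j+r\lambda^{-1}|\zeta|_j\big).\label{quad}
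\end{gather}
\end{lemma}

\begin{proof}
The first bound follows from $\Lambda_\g\lesssim\nu^{-7}$. Commuting $\inn u^2$ with $\mathsf H$ gives
\[
\zeta=\int\mu h\dd v-\mathsf H\cR\big[\inn{\om\cdot v}^2\om\cdot\nabla_v(\mu h)\big].
\]
Apart from a moment of $\pt^\g h$, the function $\pt^\g\zeta$ is thus a finite sum of terms $P(\om)\,\mathsf H\cR f$. Here $P$ is a monomial, and $|f|\lesssim r^C\mu\min(g_j,|h|_{j+1})$ when $|\g|\le j$. For each $\om$,
\[
\sup_u|\mathsf H\cR f|\lesssim\|\cR f\|_{H^1_u},\qquad\|\cR f\|_{L^2_u}\lesssim\|r^2f\|_{L^2}.
\]
By \eqref{planch} and \eqref{w}, we get $\|z_j\|_{L^2_\om}\lesssim\|r^C\mu g_j\|_{L^2_v}\lesssim\tau^{\delta-10}\fd_j$. If we use $\pt_u\cR f=\cR(\om\cdot\nabla f)$ in place of \eqref{planch}, then \eqref{sob} gives the pointwise bound $z_3\lesssim\|r^C\mu|h|_5\|_{L^2_v}\lesssim\epsilon\tau^{\delta-10}$. As $\nu^{-1}\le\tau$, this proves \eqref{zeta}.

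By \eqref{phi}, $|m|_4\lesssim\epsilon$, and hence $\phi_3\lesssim\epsilon\lambda^{-1}$. In a product of derivatives of total order at most $7$, at most one factor has order greater than $3$. The chain rule thus gives $|n|_j\lesssim|m|_j$ and $|n'|_j\lesssim|m'|_j+|m'|_3|m|_j\lesssim\phi_j$. Since $\lambda^{-1}\lesssim r$, we also obtain $|Y|_3\lesssim\epsilon$.

We apply the same argument to $\tilde a=\fa(u,Y)-\fa(u,0)$. Whenever the factor of highest order is a derivative of $Y_1=m$, its coefficient is a derivative of $\pt_{y_1}\fa$. So \eqref{symbol} gives
\[
|\tilde a|_j\lesssim e^{-u^2/2}|m|_j+r^{-\beta}\big(r^{-1}|n'|_j+|\zeta|_j\big).
\]
This is the first bound in \eqref{ta}. In particular, since $r^2\alpha\le1$,
\[
|\tilde a|_3\lesssim\epsilon r^{-\beta},\qquad|u\tilde a|_3\lesssim r^{-\beta}(\lambda^{-1}+r\tau^{-1})\lesssim r^{-\beta}(\nu/\alpha)^{1/2}.
\]
The remaining two bounds follow from \eqref{prod}, \eqref{kl} and $|n'|_3\lesssim\lambda^{-1}$.
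\end{proof}

\subsection{Proof of Proposition \ref{prop:N}}

The bounds \eqref{N1} follow from \eqref{low} and \eqref{symbol}. We prove the other bounds at a fixed $x$, in terms of $\fd_j$. They then follow by integrating in $x$ or by \eqref{sob}.

\subsubsection*{Proof of \eqref{N2}.}
Use \eqref{transfer}, the bound on $A_0^{-1/2}\om$ in \eqref{A0}, and $\lambda^{-1}\lesssim r$. Each term in $\fk_j$ is then at most a constant times
\[
r^{1/2}\cR^*\big(\Theta^7(r^2|\tilde a|_j+r|an'|_j)\big)\lesssim r^{1/2}\cR^*(\Theta^7r^{-2}\phi_j)+\tau^7r^{1/2}\cR^*(r^{-1}z_j).
\]
By \eqref{phi}, Lemma \ref{lem:R}(ii) and \eqref{w}, the first term is $\lesssim\|\Theta^7r^{-1}g_j\|_{L^2_v}\lesssim\fd_j$. Since $\cR^*(r^{-2})\lesssim r^{-1}$, the second is $\lesssim\tau^7\|z_j\|_{L^2_\om}\lesssim\fd_j$. Hence $\fk_j\lesssim\fd_j$ for $j\le7$.

\subsubsection*{Proof of \eqref{N3}.}
The largest part of $\fc$ comes from $-2ua_0n'$, which is a derivative in $u$ up to a smaller term. We therefore write
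\begin{equation}\label{split}
\begin{gathered}
\fc=\cR^*\pt_u\psi_0+\cR^*\pt_u\psi_1+\cR^*\psi_2,\\
\psi_0=-2ua_0n,\qquad\psi_1=an',\qquad\psi_2=2(ua_0)'n-2u\tilde an' .
\end{gathered}
\end{equation}
By Lemma \ref{lem:cyl} and \eqref{kl},
\begin{equation}\label{psi}
|\psi_0|_j+|\psi_1|_j+r|\psi_2|_j\lesssim r^{1-\beta}(\nu/\alpha)^{1/2}\phi_j+r^{-1}\nu^{-8}z_j .
\end{equation}
Let $W=w\,\fl\,\nu^{-1/2}\approx\tau^{1/2-\delta}\,\fl\,r^{-\ell}\Theta^{19/2}$. For $|\g|\le7$, the function $\Theta^7\Lambda_\g$ is nonincreasing. Hence Lemma \ref{lem:R}(iii) applies to $W\Lambda_\g$, with any $\ell'\in(\frac12,\ell)$. Also, $W\nu^{-8}\lesssim\tau^{10-\delta}$. Using \eqref{phi} and Lemma \ref{lem:R}(i), we find
\begin{align*}
\big\|W|\fc|_7\big\|_{L^2_v}&\lesssim\|Wr^{1-\beta}(\nu/\alpha)^{1/2}\phi_7\|_{L^2(\cY)}+\tau^{10-\delta}\|r^{-1}z_7\|_{L^2(\cY)}\\
&\lesssim\|w\,\fl\,r^{-\beta}\alpha^{-1}g_7\|_{L^2_v}+\fd_7\lesssim\fd_7 .
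\end{align*}

\subsubsection*{Proof of \eqref{N4}.}
We begin with the last two terms of \eqref{split}. By \eqref{ta}, \eqref{psi} and \eqref{kl},
\[
|\pt_u\psi_1+\psi_2|_4\lesssim\lambda^{-1}|\psi_1|_5+|\psi_2|_4\lesssim(\Theta/\tau)^{1/2}r^{-3/2}\phi_5+\nu^{-9}z_5 .
\]
Now use \eqref{transfer}, $\inn u\le\inn v$, Lemma \ref{lem:R}(ii) and \eqref{w}:
\begin{align*}
|\cR^*(\pt_u\psi_1+\psi_2)|_4&\lesssim\tau^{-1/2}r^{1/2}\cR^*(\Theta^5r^{-2}\phi_5)+\tau^9\|z_5\|_{L^2_\om}\\
&\lesssim\tau^{-1/2}\|\Theta^5r^{-1}g_5\|_{L^2_v}+\tau^{\delta-1}\fd_5\lesssim\tau^{-\frac12-\delta}\fd_5 .
\end{align*}

For the first term we use the angular part of the dissipation. Let $|\g|\le4$ and $\psi=\om^{\g_v}\pt^\g\psi_0$. Since $|m|_4\lesssim\epsilon$,
\[
\Lambda_\g|\psi|\lesssim r^{-2}|m|_4,\qquad\Lambda_\g\big(|\pt_u\psi|+|\nabla_\om\psi|\big)\lesssim r^{-2}\big(\lambda^{-1}|m|_5+|\nabla_\om m|_4\big).
\]
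Put $W_1=\Theta^4r^{\delta-3}$. By Lemma \ref{lem:R}(iv), \eqref{transfer} and $\inn v^{\delta-1}\le\inn u^{\delta-1}$,
\[
|\cR^*\pt_u\psi_0|_4\lesssim\Big\|\sup_uW_1\big(\lambda^{-1}|m|_5+|\nabla_\om m|_4\big)\Big\|_{L^2_\om}+\Big\|\sup_uW_1|m|_4\Big\|_{L^{2/\delta}_\om}.
\]
We apply the embeddings $H^1_u\subset L^\infty_u$ and $H^1(\Sp;H^1_u)\subset L^{2/\delta}(\Sp;L^\infty_u)$, and then \eqref{phi}, Lemma \ref{lem:R}(i), \eqref{kl} and \eqref{w}. This gives
\begin{align*}
|\cR^*\pt_u\psi_0|_4&\lesssim\big\|W_1\lambda^{-1}(\phi_5+|\nabla_\om m|_5)\big\|_{L^2(\cY)}\lesssim\|W_1\lambda^{-1}r^{1/2}g_5\|_{L^2_v}\\
&\lesssim\tau^{-1/2}\|\Theta^5r^{\delta-1}g_5\|_{L^2_v}\lesssim\tau^{-\frac12-\delta}\fd_5 .
\end{align*}

\subsubsection*{Proof of \eqref{N5}.}
By \eqref{N1}, the bracket in \eqref{form2} is $O(\epsilon)\,a_0(|\om\cdot\nabla_vh|+|m'|)$. The first bound then follows from \eqref{CS} and from $\int_\cY M_0a_0m'^2\le\int\mu|\nabla_vh|_{A_0}^2$, which is the inequality $\cQ\ge0$.

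Each term of the bracket is a product of two of the factors $\tilde a$, $\om\cdot\nabla_vh$, $n'$, $an'$, $h$, $a_0m$. By Lemma \ref{lem:cyl} and $\kappa\ge1$, the $x$-derivatives of these factors are $O(\epsilon\inn v)$ up to order $3$, and $O(\inn v^C(g_7+\phi_7+z_7))$ up to order $7$. The Gaussian absorbs all powers of $\inn v$. So for $|\g|\le7$,
\[
|A_0^{-1/2}\pt_x^\g\bG|_\mu\lesssim\epsilon\big(\|r^{-31}g_7\|_{L^2_v}+\|r^{-33}\phi_7\|_{L^2(\cY)}+\|z_7\|_{L^2_\om}\big)\lesssim\epsilon\tau^{\delta-10}\fd_7,
\]
by Lemma \ref{lem:R}(i), \eqref{w} and \eqref{zeta}. \qed

\section{Energy Estimates}\label{sec:en}

\subsection{Projection Estimates}

We recover the macroscopic part with a compensating matrix of Shizuta and Kawashima \cite{SK}.

\begin{lemma}\label{lem:hypo}
There is a quadratic form $\cH(g)\approx\|g\|_\mu^2$ with the following property. Suppose that $\cT g=Lg+\dv\bG$ for some vector field $\bG$, and that $\int\bP g\dd x=0$ at all times. Then
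\[
\frac{\mathrm d}{\mathrm dt}\cH(g)+c\|g\|_\cD^2\le C\|A_0^{-1/2}\bG\|_\mu^2 .
\]
\end{lemma}

\begin{proof}
We treat each Fourier mode $\hat g$ in $x$ separately. First,
\[
\frac{\mathrm d}{\mathrm dt}|\hat g|_\mu^2+2\cQ(\hat g)\le2|A_0^{-1/2}\hat\bG|_\mu|\hat g|_\cD .
\]
For the zero mode, $\bP\hat g=0$ and Lemma \ref{lem:coer} concludes.

Consider a frequency $k\ne0$. Let $\bE$ be the orthogonal projection onto the polynomials of degree at most $3$. Put $\mathbf Q=\bE-\bP$ and $\mathbf V=\bE\,(v\cdot k/|k|)\,\bE$, and let $\sum_j\theta_j\bE_j$ be the spectral decomposition of $\mathbf V$ on the range of $\bE$. On the range of $\bP$, the operator $\mathbf V$ raises the degree, so no eigenvector lies there. Hence $\mathbf Q_0=\sum_j\bE_j\mathbf Q\bE_j\ge c\bE$. The skew-adjoint operator $\Sigma=\sum_{j\ne l}(\theta_j-\theta_l)^{-1}\bE_j\mathbf Q\bE_l$ satisfies $\Sigma\mathbf V-\mathbf V\Sigma=\mathbf Q_0-\mathbf Q$. By rotation invariance, the constants do not depend on $k$.

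The polynomials $\mathbf Q\hat g$, $\bE\,v(I-\bE)\hat g$ and $\bE L\hat g$ all have norm $O(\cQ(\hat g)^{1/2})$. For the first two this follows from \eqref{landau}, and for the third from the Cauchy--Schwarz inequality for $\cQ$. As $|k|\ge1$, we obtain
\begin{align*}
\frac1{|k|}\frac{\mathrm d}{\mathrm dt}\inn{i\Sigma\hat g,\hat g}_\mu&\ge\inn{(\mathbf Q_0-\mathbf Q)\hat g,\hat g}_\mu-C|\bE\hat g|_\mu\big(\cQ(\hat g)^{1/2}+|A_0^{-1/2}\hat\bG|_\mu\big)\\
&\ge\frac c2|\bP\hat g|_\mu^2-C\cQ(\hat g)-C|A_0^{-1/2}\hat\bG|_\mu^2 .
\end{align*}
Let $\cH$ be the sum over all modes of $|\hat g|_\mu^2-\sigma|k|^{-1}\inn{i\Sigma\hat g,\hat g}_\mu$, with $\sigma$ small and no correction at $k=0$. The result follows from Lemma \ref{lem:coer}.
\end{proof}

\subsection{A Pointwise Inequality}

The same computation will give the $L^2$ and the $L^\infty$ estimates. For $\theta\in(0,1)$ and $(\xi,\eta)\in\R^3\times\R^3$, which stand for $(\nabla_xh,\nabla_vh)$, define $G=G_1+G_2$ by
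\[
G_1=\theta^2\Big(|\xi|^2+\Big|\xi+\frac\eta\tau\Big|^2\Big),\qquad G_2=\frac\alpha\nu\Big(|\eta|^2+\frac\theta\nu\,\xi\cdot\eta+\frac{\theta^2}{\nu^2}|\xi|^2\Big).
\]
Uniformly in $\theta$, we have
\begin{equation}\label{G}
G\approx\theta^2\kappa^2|\xi|^2+\Big(\frac{\theta^2}{\tau^2}+\frac\alpha\nu\Big)|\eta|^2,\qquad\alpha G\lesssim\nu G_2 .
\end{equation}
Let $\nabla=\nabla_{x,v}$, and let $(\cdot,\cdot)_G$ be the scalar product $G^{\otimes j}$ on $j$-tensors. Put
\[
e_j=(\nabla^jh,\nabla^jh)_G,\qquad d_j=\sum_{i,l}A_0^{il}\,(\pt_{v_i}\nabla^jh,\pt_{v_l}\nabla^jh)_G .
\]

\begin{lemma}\label{lem:point}
There are constants $\theta,\iota_0,\dots,\iota_7>0$ such that the following holds. Let $A_1(t,x,v)$ be symmetric with $\frac12A_0\le A_1\le2A_0$, and let $\cP=\cT-A_1:\nabla_v^2-U_0\cdot\nabla_v$. For $N\le7$, set $e=\sum_{j\le N}\iota_je_j$ and $d=\sum_{j\le N}\iota_jd_j$. Then, for smooth $h$,
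\[
\cP e+\frac14d\le2\sum_{j\le N}\iota_j(\nabla^jh,S_j)_G,\qquad S_j=\nabla^j(\cT h-\cL_0h)-(A_1-A_0):\nabla_v^2\nabla^jh .
\]
\end{lemma}

\begin{proof}
Constants in this proof do not depend on $\theta$. For $j=0$, we have $\cP e_0+d_0\le2hS_0$. Let $j\ge1$, and let $e_j'$ be $e_j$ with $G$ replaced by $G_2$ in one slot. By \eqref{G}, $\alpha e_j\lesssim\nu e_j'$. We have
\[
\cP\nabla^jh=S_j+[\cT,\nabla^j]h+[\nabla^j,\cL_0]h .
\]
Thus $\cP e_j+d_j$ is at most $2(\nabla^jh,S_j)_G$ plus three groups of terms.

\emph{Velocity derivatives of $G$.} The form $G$ is radial, and $|r^i\pt_r^iG|\lesssim G$ for $i=1,2$. Moreover $|A_1|\lesssim r^{-1}$, $|U_0|\lesssim r\alpha$ and $|\nabla_vr|_{A_1}^2\lesssim\alpha$. So these terms are $O(\alpha e_j+(\alpha e_jd_j)^{1/2})$.

\emph{The collision commutator.} Each of its terms has at least one $v$-derivative on $A_0$ or $U_0$. The coefficient of $|\eta|^2$ in \eqref{G} is at most $2$. In the terms with $\nabla_v^2$, we use one such weight for the additional $v$-derivative that falls on $h$. By \eqref{dA0}, these terms are $O\big((\alpha e_j)^{1/2}\sum_{i\le j}d_i^{1/2}\big)$.

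\emph{The transport commutator and $\pt_tG$.} Since $[\cT,\nabla_v]=-\nabla_x$, these terms add up to $j$ times $e_j$ with $G$ replaced in one slot by $\dot G=(\pt_t-\xi\cdot\nabla_\eta)G$. We have $\dot G_1=-2\theta^2\tau^{-1}|\xi+\eta/\tau|^2\le0$. Next, $|\pt_tG_2|\lesssim\nu G_2$, because $|\pt_t\nu|\le\nu^2$. Finally,
\[
-\xi\cdot\nabla_\eta G_2=-\frac\alpha\nu\Big(2\xi\cdot\eta+\frac\theta\nu|\xi|^2\Big)\le-\frac{\alpha\theta}{2\nu^2}|\xi|^2+\frac{2\alpha}\theta|\eta|^2\le-\frac\nu{3\theta}G_2+\frac{3\alpha}\theta|\eta|^2 .
\]
So these terms are at most $(C-\frac1{3\theta})\nu e_j'+C\theta^{-1}d_{j-1}$.

Adding the three groups and using Young's inequality, we get
\[
\cP e_j+\frac12d_j\le2(\nabla^jh,S_j)_G+\Big(C-\frac1{3\theta}\Big)\nu e_j'+\frac C\theta\sum_{i<j}d_i .
\]
Choose $\theta$ so that $3C\theta\le1$, and then take $\iota_j=\iota^j$ with $\iota$ small.
\end{proof}

From now on $\theta$ and the $\iota_j$ are fixed, so that $e\approx|h|_N^2$ and $d+\nu e\approx g_N^2$.

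\subsection{$L^2$ and $L^\infty$ Estimates}

We now view \eqref{form1} as a linear equation on a compact interval $I=[t_0,t_1]$, with $\tilde A$, $\tilde U$ and $S$ given. We assume that $\tilde A$ is symmetric and that
\begin{equation}\label{hyp}
|y\cdot\tilde Ay|\le\epsilon_2|y|_{A_0}^2,\qquad\int_I\fk^2\dd t\le1,
\end{equation}
where $\epsilon_2$ is a small constant. We also assume that $|S|_7\le S'+S''$, and that the quantities
\[
N'=\|w\,\fl\,\nu^{-1/2}S'\|_{L^2(I;L^2)},\qquad N''=\|wS''\|_{L^1(I;L^2)},\qquad N_\infty=\big\||S|_4\big\|_{L^1(I;L^\infty)}
\]
are finite. Define
\[
\cK(t)=\tau^{20-2\delta}\sum_{|\g|\le7}\|r^{-1/2}\pt_x^\g h\|_\mu^2 .
\]
By \eqref{w}, $\cK\lesssim E$.

\begin{proposition}\label{prop:lin}
If $\tn h_{\{t_0\}}<\infty$, then \eqref{form1} has a unique solution with $\tn h_I<\infty$. For every $\sigma\in(0,1)$, it satisfies
\begin{align}
Z_I&\le C\big(\tn h_{\{t_0\}}+N_\infty\big),\label{linZ}\\
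X_I^2&\le CE(t_0)+\sigma N'^2+CN''^2+C_\sigma\int_I\cK\dd t .\label{linX}
\end{align}
The constants do not depend on $I$, and $\epsilon_2$ and $C$ do not depend on $\sigma$.
\end{proposition}

\begin{proof}
We first assume that the coefficients are smooth, and that $h$ is smooth and rapidly decaying.

\emph{Proof of \eqref{linZ}.} Apply Lemma \ref{lem:point} with $N=4$ and $A_1=A_0+\tilde A$. Then
\[
S_j=[\nabla^j,\tilde A]:\nabla_v^2h+\nabla^j\big((\nabla_v\cdot\tilde A-\tilde U)\cdot\nabla_vh\big)+\nabla^jS .
\]
The factor $\lambda^{-1}$ in $\fk_5$ pays for the additional $v$-derivative, whether it falls on $h$ or on $\tilde A$. Hence $(S_j,S_j)_G^{1/2}\lesssim\fk_5d^{1/2}+|S|_4$, and so $\cP e\le C\fk^2e+C|S|_4e^{1/2}$. The maximum principle and Gr\"onwall's lemma give \eqref{linZ}.

\emph{Proof of \eqref{linX}.} Apply Lemma \ref{lem:point} with $N=7$ and $A_1=A_0$. We have
\[
\iint w^2\,\cP e=\frac{\mathrm d}{\mathrm dt}\iint w^2e-\iint e\,\big[\pt_tw^2+\nabla_v\cdot(\alpha_1\nabla_vw^2)+2\nabla_v\cdot(w^2A_0v)\big].
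\]
By the choice of $c_0$, $\pt_t\log w^2\le-2\delta/\tau+\alpha_1$. Also, $v\cdot\nabla_v\log w^2\le-2\ell|v|^2/r^2$. Since $\ell>\frac12$, Lemma \ref{lem:A} shows that the bracket is at most
\[
w^2\big(-2\delta/\tau-\alpha_1+C\alpha/\fl\big)\le w^2(-c\nu+C\nu/\fl).
\]

For $|\g|\le7$, Leibniz's rule gives
\[
\Lambda_\g|A_0^{-1/2}\pt^\g(\tilde A\nabla_vh)|\lesssim\epsilon_2g_7+\fk_5|h|_7+\fk_7|h|_2,\qquad\Lambda_\g|\pt^\g(\tilde U\cdot\nabla_vh)|\lesssim\fk_5g_7+\fk_7g_1 .
\]
In the term $\nabla_v\cdot\nabla^j(\tilde A\nabla_vh)$ we integrate by parts. A derivative that falls on $w^2G^{\otimes j}$ is radial, so it costs a factor $|\nabla_vr|_{A_0}\lesssim\nu^{1/2}$. By \eqref{sob}, the terms with $\tilde A$ and $\tilde U$ then contribute at most $C\epsilon_2D+C\fk E^{1/2}D^{1/2}$. Using Young's inequality for these terms and for $S'$, we obtain
\begin{multline*}
\frac{\mathrm d}{\mathrm dt}\iint w^2e+cD\le C\fk^2E+C\|wS''\|_{L^2}E^{1/2}\\
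+\sigma\|w\,\fl\,\nu^{-1/2}S'\|_{L^2}^2+\frac C\sigma\iint\frac{\nu}{\fl}\,w^2|h|_7^2 .
\end{multline*}
The part of the last integral where $|v|\ge R$ is at most $D/\log R$. On the ball $|v|\le R$ we have $\nu\approx\kappa\approx\lambda\approx1$, $A_0\approx I$ and $w\approx\tau^{10-\delta}$, with constants depending on $R$. There we apply the interpolation inequality
\[
\|f\|_{H^i_v}\le\sigma'\|f\|_{H^{i+1}_v}+C_{R,\sigma'}\|f\|_{L^2_v}
\]
to $f=\pt_x^\g h$, with $i=7-|\g|$. Taking $R$ large and then $\sigma'$ small, we bound the last term by $\frac c2D+C_\sigma\cK$. Gr\"onwall's lemma gives \eqref{linX}, after $\sigma$ is renamed.

\emph{Existence.} Extend $\tilde A,\tilde U,S$ by zero outside $I$ and mollify them in $(t,x,v)$. Mollify the data too, and cut off $S$ and the data at large $v$. The weights and $A_0$ are comparable at points within unit distance, so the hypotheses persist up to a constant factor. In the variables $(x-tv,v)$, the equation is degenerate parabolic, with smooth coefficients that are bounded together with all their derivatives.

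By Oleinik's theorem \cite[Section 3.2]{SV}, such an equation, with data and source of the same regularity, has a unique bounded classical solution, and all derivatives of this solution are bounded. Conjugating by powers of $r$ preserves this class of equations, so the solution decays rapidly. It therefore obeys \eqref{linZ} and \eqref{linX}. Since $\cK\lesssim E$, these bounds are uniform, and a weak limit is a solution of finite norm that satisfies \eqref{linZ}.

\emph{Uniqueness.} The difference of two solutions satisfies
\[
\cT g=\dv\big((A_0+\tilde A)\nabla_vg\big)+(2\tilde Av-\tilde U)\cdot\nabla_vg .
\]
Hence $\frac{\mathrm d}{\mathrm dt}\|g\|_\mu^2\lesssim(1+\fk^2)\|g\|_\mu^2$, and $g=0$.

\emph{Validity of \eqref{linX} for the limit.} For $|\g|\le7$ we have, locally in $v$, $\pt^\g h\in L^\infty_tL^2_{x,v}\cap L^2_{t,x}H^1_v$ and $\cT\pt^\g h\in L^2_{t,x}H^{-1}_v+L^1_tL^2_{x,v}$. Mollification in $(x,v)$ and Friedrichs' lemma therefore justify the computation above, with $w$ multiplied by a radial cutoff at $|v|\approx R'$. The additional errors are $O\big(\int_I\iint_{|v|\approx R'}w^2g_7^2\big)$, and they vanish as $R'\to\infty$.
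\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec:1}

\subsection*{STEP 1) Size of the source.}

Let $\tn h_I\le\epsilon$ with $\epsilon$ small, and form $\tilde A$, $\tilde U$ and $S=-\fc(1+h)$ from $h$. By \eqref{N1} and \eqref{N2}, the hypothesis \eqref{hyp} holds. By \eqref{prod}, we may take $S'=C|\fc|_7$ and $S''=C|\fc|_3|h|_7$. Also, $|S|_4\lesssim|\fc|_4$. Since $\tau^{-1/2-\delta}\in L^2(\R_+)$, the bounds \eqref{N3} and \eqref{N4} give
\begin{equation}\label{source}
N'\lesssim X_I,\qquad N''\lesssim\epsilon X_I,\qquad N_\infty\lesssim\min(1,|I|^{1/2})X_I .
\end{equation}

\subsection*{STEP 2) Local existence and uniqueness.}

We claim that there are $T_*,C_1>0$, independent of $t_0$, with the following property. If $\epsilon'=\tn h_{\{t_0\}}$ is small, then there is a solution on $I=[t_0,t_0+T_*]$ with $\tn h_I\le C_1\epsilon'$.

Let $h^0=0$. Let $h^{i+1}$ solve \eqref{form1} with the given data, where $\tilde A,\tilde U,S$ are formed from $h^i$. If $\tn{h^i}_I\le C_1\epsilon'$, then Proposition \ref{prop:lin}, \eqref{source} and $\cK\lesssim E$ give
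\[
\tn{h^{i+1}}_I\le C\epsilon'+C\big(\sigma^{1/2}+C_1\epsilon'+T_*^{1/2}\big)C_1\epsilon'+C_\sigma T_*^{1/2}\tn{h^{i+1}}_I .
\]
Take $C_1=4C$, then $\sigma$ small, and then $T_*$ and $\epsilon'$ small. This gives $\tn{h^{i+1}}_I\le C_1\epsilon'$.

For $i\geq1$, the difference $g^i=h^{i+1}-h^i$ vanishes at $t_0$ and solves
\[
\cT g^i=\dv\big(A^i\nabla_vg^i+(A^i-A^{i-1})\nabla_vh^i-(1+h^i)(b^i-b^{i-1})\big)-b^i\cdot\nabla_vg^i-\fc^{i-1}g^{i-1}.
\]
All iterates satisfy $|\nabla_vh|+|n'|\lesssim\tau$. Write $\Delta$ for the difference between the quantities formed from $h^i$ and from $h^{i-1}$. By \eqref{symbol},
\[
|\Delta a|+|\Delta(an')|\le C_Ia_0\big(|\Delta m|+|\Delta m'|+|\Delta\zeta|\big).
\]
Hence \eqref{CS} and Lemma \ref{lem:R}(v) give
\[
\|A_0^{-1/2}\Delta A\|_\mu+\|A_0^{-1/2}\Delta b\|_\mu\le C_I\|g^{i-1}\|_\mu,\qquad|A_0^{-1/2}b^i|\le C_I .
\]
Since $A^i\ge\frac12A_0$, it follows that
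\[
\frac{\mathrm d}{\mathrm dt}\|g^i\|_\mu^2\le C_I\big(1+\|\fc^{i-1}\|_{L^\infty}\big)\big(\|g^i\|_\mu^2+\|g^{i-1}\|_\mu^2\big).
\]
By \eqref{N4}, the functions $\|\fc^{i-1}\|_{L^\infty}$ are bounded in $L^2(I)$. Gr\"onwall's lemma and the Cauchy--Schwarz inequality give $\|g^i(t)\|_\mu^4\le C_I\int_{t_0}^t\|g^{i-1}\|_\mu^4$. Thus $\|g^i\|_\mu^4\le C_I^{i+1}/i!$, and $h^i$ converges in $C(I;L^2(\mu\dd x\dd v))$.

By interpolation, $h^i$ and $\nabla_vh^i$ converge locally uniformly. The coefficients $A^i$ and $b^i$ converge locally in $L^2$. The limit therefore solves \eqref{eqh}, and it keeps the bound $C_1\epsilon'$ by lower semicontinuity. The same estimate, applied to the difference of two solutions of small norm, proves uniqueness.

\subsection*{STEP 3) The uniform bound.}

Let $h$ be a solution on $[0,T]$ whose data satisfy \eqref{data}, and suppose that $\tn h_{[0,T]}\le\epsilon_1$. We show that, if $\epsilon_1$ is small,
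\begin{equation}\label{apriori}
\tn h_{[0,T]}\le C_0[h_0],
\end{equation}
with $C_0$ independent of $T$. Write $X(t)=X_{[0,t]}$. By \eqref{linX} and \eqref{source}, with $\sigma$ and $\epsilon_1$ small,
\begin{equation}\label{XK}
X(t)^2\lesssim E(0)+\int_0^t\cK .
\end{equation}

By the conservation laws, Lemma \ref{lem:hypo} applies to each $\pt_x^\g h$ with $|\g|\le7$. Let $\cH_7=\tau^{20-2\delta}\sum_{|\g|\le7}\cH(\pt_x^\g h)$. Using \eqref{N5} and $r^2\alpha\ge r^{-1}$, we get
\[
\frac{\mathrm d}{\mathrm dt}\cH_7+c\cK\le C\epsilon_1^2D+20\tau^{-1}\cH_7 .
\]
For every $\sigma'>0$ we have $\tau^{-1}\le\sigma'r^{-1}+\sigma'^{-2}\tau^{-3}r^2$. Also, $\tau^{20-2\delta}r^2\mu\lesssim w^2$ by \eqref{w}. So the last term is at most $\frac c2\cK+C\tau^{-3}E$. We integrate in time and insert the result into \eqref{XK}:
\[
X(t)^2\lesssim E(0)+\epsilon_1^2X(t)^2+\int_0^t(1+t')^{-3}X(t')^2\dd t' .
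\]
For small $\epsilon_1$, Gr\"onwall's lemma gives $X(T)^2\lesssim E(0)$. Then \eqref{linZ} and \eqref{source} give $Z_{[0,T]}\lesssim[h_0]+X(T)$. This proves \eqref{apriori}.

\subsection*{STEP 4) Continuation.}

Suppose that the solution exists on $[0,T]$ and satisfies \eqref{apriori}. By Step 2, it extends to $[0,T+T_*]$ with norm at most $(1+C_1)C_0\epsilon_0$. This is at most $\epsilon_1$ if $\epsilon_0$ is small, so Step 3 gives \eqref{apriori} on the longer interval. By induction, starting from $T=0$, the solution is global. The pointwise bounds in the theorem follow from $\kappa\ge1$ and $\lambda\gtrsim r^{-1}$. \qed

\section{Proof of Theorem \ref{thm2}}\label{sec:2}

Note that $\|\mu^{-1/2}(F-\mu)\|_{L^2}=\|h\|_\mu$. We may assume $t\ge1$. Set $R^2=4+\Gamma(t)$. By the definitions of $\alpha$ and $\Gamma$,
\begin{equation}\label{choice}
R^2\approx tR^2\alpha(R)\approx\Gamma(t).
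\end{equation}

\subsection*{STEP 1) Upper bound.}

Lemma \ref{lem:hypo} and the first bound in \eqref{N5} give, for small $\epsilon_0$,
\begin{equation}\label{diss}
\frac{\mathrm d}{\mathrm dt}\cH(h)+c\|h\|_\cD^2\le0 .
\end{equation}
We split the velocities at $r=R$, following Caflisch \cite{Caflisch} and Strain and Guo \cite{SG}. Since $r^2\alpha$ is nonincreasing and $|h|\lesssim[h_0]$, at all times
\[
\|h\|_\cD^2\ge R^2\alpha(R)\big(\|h\|_\mu^2-Ce^{-R^2/2}[h_0]^2\big).
\]
Integrating \eqref{diss} over $[0,t]$ with $R$ fixed, we get $\|h(t)\|_\mu^2\lesssim(e^{-ctR^2\alpha(R)}+e^{-R^2/2})[h_0]^2$. The upper bound follows from \eqref{choice}.

\subsection*{STEP 2) Lower bound.}

Fix a nonzero $\varphi\in C_c^\infty(0,1)$ and let $f=v_1v_2\,\varphi(R(|v|-R))$. Then $\bP f=0$, and $\mu\approx e^{-R^2}$ on the support of $f$. By \eqref{A0},
\[
[f]\lesssim R^C,\qquad|f|_\mu\gtrsim e^{-R^2},\qquad\cQ(f)\le\int\mu|\nabla_vf|_{A_0}^2\lesssim R^2\alpha(R)|f|_\mu^2 .
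\]
By Lemma \ref{lem:coer}, the form $\cQ$ is closed on $\{|g|_\mu+|g|_\cD<\infty\}$, so it defines $L$ as a self-adjoint operator. The spectral theorem, Jensen's inequality and \eqref{choice} give
\[
|e^{tL}f|_\mu\ge|f|_\mu\exp\big(-t\cQ(f)/|f|_\mu^2\big)\ge e^{-C\Gamma(t)}[f].
\]

Let $h$ be the solution with data $h_0=\sigma f$, where $\sigma\to0$. By uniqueness, $h$ does not depend on $x$. By \eqref{N5} and \eqref{diss}, $\int_0^\infty\|A_0^{-1/2}\bG\|_\mu^2=O(\sigma^4)$. Lemma \ref{lem:hypo}, applied to the difference between $h$ and the linear solution, gives $\|h(t)-\sigma e^{tL}f\|_\mu=O(\sigma^2)$. The lower bound follows for small $\sigma$. \qed

\section{Proof of Proposition \ref{prop3}}\label{sec:3}

We make a hole in the tail of $\mu$. Choose $\varphi\in C_c^\infty((-1,1);[0,1])$ with $\varphi(y)=1-y^2$ near $0$, and $\psi\in C_c^\infty(\R^2;[0,1])$ with $\psi=1$ on the unit disc. For large $R$, set
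\[
h_R=-(1-R^{-3})\,\varphi(v_1-R)\,\psi\Big(\frac{(v_2,v_3)}{\log R}\Big)+\tilde h_R .
\]
Here $\tilde h_R$ is a combination of five fixed smooth functions supported in the unit ball, chosen so that the five moments of $\mu h_R$ vanish. Its coefficients are $O(e^{-R^2/2})$. Thus $1+h_R>0$, and $\|\inn v^{-\sigma}h_R\|_{H^N}\le C_{\sigma,N}R^{-\sigma}\log R\to0$.

For $\om=e_1$ and $u>1$, we have $1+m=1-\vartheta\varphi(u-R)$ for a constant $\vartheta\in[1-2R^{-3},1)$. Hence
\[
M(e_1,R)\le2R^{-3}M_0(R),\qquad M(e_1,R+R^{-1})\ge e^{-3}R^{-2}M_0(R).
\]
So $M'(e_1,\cdot)$ is positive at some point of $(R,R+R^{-1})$, while it is negative at $R+2$. By continuity, for every $\om$ near $e_1$, the smooth function $q=\pi M'$ has a zero $u_\om\in(R,R+2)$.

On this interval $q$ and $p-p_0$ are $O(e^{-R^2/4})$, so $p\approx R^{-2}$ and \eqref{Jres} applies. Since $M>0$, we get $a\ge c_R|u-u_\om|^{-1}$ near $u_\om$. Therefore
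\[
\int_{|v|\le R+3}\operatorname{tr}A\dd v=\pi\int_\cY a\,\big((R+3)^2-u^2\big)_+\dd\om\dd u=\infty .
\]
Any sequence $R_i\to\infty$ gives the proposition. \qed

\end{document}
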